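\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{bbm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{fact}{Fact}

\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\exend}{\hfill$\Diamond$}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Sp}{Sp}
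\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\trace}{tr}
\DeclareMathOperator{\card}{card}

\begin{document}

\title[Quantum limits of cat maps]
{Quantum limits of cat maps and orbit segments \\[2mm]
on the lattices of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The semiclassical measures of quantum cat maps are studied by means
  of the classical orbits on the rational lattices of the torus. For
  quasimodes of logarithmic width and almost all values $1/n$ of
  Planck's constant, these measures are determined completely. Any
  invariant measure can appear next to Lebesgue measure, and its
  maximal weight is the top eigenvalue of the prolate spheroidal
  problem. In particular, all quasimodes of width $o(1/\log n)$
  equidistribute, and this order is sharp. The symplectic matrices
  with the latter property are characterised. On the $2$-torus, at
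  most $X^{1/2+o(1)}$ values $n\le X$ have to be excluded for it.
\end{abstract}

\maketitle

\section{Introduction}

A symplectic integer matrix $M$ acts on the torus
$\TT^d=\RR^d/\ZZ^d$, where it permutes the lattice $L_n$ of rational
points with denominator $n$, for each $n$. It can also be quantised
\cite{HB}. This gives a sequence of unitary matrices $U_n$, known as a
\emph{quantum cat map}, where $1/n$ is Planck's constant and $U_n$
reflects the action of $M$ on $L_n$. As $n\to\infty$, the distribution
of a sequence of states in phase space is described by its
\emph{semiclassical measures}. For exact or approximate eigenvectors,
these measures are invariant under $M$, and a central problem of
quantum chaos is to decide which invariant measures occur; see
\cite{No} for a survey. One speaks of \emph{quantum unique ergodicity}
(QUE) when Lebesgue measure is the only one \cite{RS}.

The purpose of this article is to solve that problem for almost all
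$n$, for all states whose spectrum lies in an arc of length
$O(1/\log n)$. Our point of departure is the work of Baake, Roberts
and Weiss \cite{BRW}, who investigated the orbit statistics of $M$ on
the individual lattices $L_n$, with the influence of these statistics
on $U_n$ as one motivation. Which local statistic governs the
semiclassical measures? On how many lattices does it behave badly?

So far, the answer has mainly been sought in the period $\per(M,n)$ of
$M$ on $L_n$. For $d=2$, periods of order $\log n$ permit eigenvectors
with half of their mass on a periodic orbit \cite{FND}, which is the
maximum \cite{FN}; see \cite{Ko} for recent work on this regime.
Kurlberg and Rudnick \cite{KR} used long periods to prove QUE along a
set of integers of density one, and Bourgain \cite{Bo} obtained a
polynomial rate along such a set from sum-product estimates. For
$d>2$, Kelmer \cite{Ke} found that invariant rational isotropic
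subspaces destroy QUE. In their absence, Kurlberg, Ostafe, Rudnick and
Shparlinski \cite{KORS} proved QUE along a set of density one,
provided that the eigenvalues of $M$ are simple and no quotient of two
of them is a root of unity; see \cite{BS} for prime powers. These
proofs average over times as long as a power of $n$. As far as we
know, they give no power saving for the number of exceptional $n$.

The natural time scale is much shorter. It is the \emph{Ehrenfest
  time} $\tau_n=\log n/\log\lambda$, with $\lambda$ the spectral
radius of $M$, which bounds the range where the quantum evolution is
understood for all $n$; compare \cite{BD}. Its spectral counterpart
are quasimodes of width $c/\tau_n$. On hyperbolic surfaces, Brooks
\cite{Br} showed that quasimodes of such logarithmic width can put
positive mass on a closed geodesic, and he conjectured that QUE holds
for any smaller order of width. Further constructions are given in
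\cite{EN,ES}, where \cite{ES} obtains a positive weight for an
arbitrary invariant measure. We know of no chaotic system for which
the optimal weight has been found. Does the conjectured threshold hold
for cat maps, and which measures occur at the threshold?

Both questions are answered below, for almost all $n$.
Section~\ref{sec:setting} fixes the setting and provides an elementary
inequality for operators that commute up to phases.
Section~\ref{sec:orbits} identifies the relevant local statistic,
namely the distribution of the points of $L_n$ next to $0$ between the
times $\tau_n$ and $K\tau_n$, and shows that it is uniform for almost
all $n$. In Section~\ref{sec:measures}, we assume that all powers of
$M$ have irreducible characteristic polynomials, which covers the
hyperbolic matrices for $d=2$. Theorem~\ref{thm:main} says that, along
a set of density one, the semiclassical measures of states with
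spectrum in an arc of length $2c/\tau_n$ are \emph{precisely}
\[
   \bigl(1-\varLambda(c)\bigr)\Leb \, + \, \varLambda(c)\,\mu ,
\]
where $\mu$ is any invariant probability measure and $\varLambda(c)$
is the top eigenvalue in the concentration problem of Slepian and
Pollak \cite{SP}. Since $\varLambda(c)\sim c/\pi$ as $c\to 0$, the
analogue of the conjecture of Brooks follows
(Corollary~\ref{coro:que}). Theorem~\ref{thm:dichotomy} gives a
dichotomy for general $M$: either this strong form of QUE holds for
almost all $n$, or QUE fails along every sequence. In particular, the
conditions on the eigenvalues in \cite{KORS} are not needed. Finally,
Theorem~\ref{thm:exceptional} in Section~\ref{sec:exceptional} shows
that QUE on $\TT^2$ requires the exclusion of at most $X^{1/2+o(1)}$
values $n\le X$. Neither periods nor sum-product estimates enter the
proofs.

\section{Notation and general setting}\label{sec:setting}

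This section collects the standard material that we need, followed by
the inequality on which our upper bounds rest.

\subsection{Lattices and quantisation}

Let $d=2g$ and $e(t)=\ee^{2\pi\ii t}$. Points $x\in\TT^d$ are columns,
while frequencies $u=(u_1,u_2)\in\ZZ^g\times\ZZ^g$ are rows. We set
$L_n=\frac{1}{n}\ZZ^d/\ZZ^d$ and
$\omega(u,v)=u_1\cdot v_2-u_2\cdot v_1$. Throughout,
$M\in\Sp(d,\ZZ)$ satisfies the usual parity condition
$M\equiv\one$ mod $2$. On $\cH_n=\ell^2\bigl((\ZZ/n\ZZ)^g\bigr)$, the
Weyl operators $W(u)$ are defined by
\[
   \bigl(W(u)\psi\bigr)(q) \, = \,
   e\bigl(\tfrac{u_1\cdot u_2}{2n}+\tfrac{u_2\cdot q}{n}\bigr)\,
   \psi(q+u_1).
\]
They are unitary, with $W(u)^*=W(-u)$ and
\begin{equation}\label{eq:weyl}
   W(u)W(v) \, = \, e\bigl(\tfrac{\omega(u,v)}{2n}\bigr)W(u+v)
   \, = \, e\bigl(\tfrac{\omega(u,v)}{n}\bigr)W(v)W(u).
\end{equation}
A smooth function $f(x)=\sum_u\widehat f(u)\,e(ux)$ is quantised as
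$\Op(f)=\sum_u\widehat f(u)\,W(u)$. There is a unitary operator
$U=U_n$, unique up to a phase, such that
\begin{equation}\label{eq:egorov}
   U^{-1}W(u)\,U = W(uM) \quad\text{and thus}\quad
   U^{-1}\Op(f)\,U = \Op(f\circ M);
\end{equation}
see \cite[Sec.~1.1]{KORS} and references therein. The dependence on
$n$ is often suppressed.

\begin{fact}\label{fact:calculus}
  For fixed $a,b\in C^\infty(\TT^d)$ and $n\to\infty$, one has
  $\lVert\Op(a)\Op(b)-\Op(ab)\rVert\to 0$ and
  $\lVert\Op(a)\rVert\le\sup\lvert a\rvert+o(1)$. If $a\ge 0$, then
  $\Op(a)\ge -o(1)$.
\end{fact}
\begin{proof}
  The first claim follows from \eqref{eq:weyl} by dominated
  convergence. For the last one, write $a+\eps$ as the square of a
  smooth real function. Applying it to
  $\sup\lvert a\rvert^2-\lvert a\rvert^2$ gives the norm bound.
\end{proof}

We call $M$ \emph{totally irreducible} when the characteristic
polynomial of each positive power of $M$ is irreducible over $\QQ$.
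For $d=2$, this just means that $M$ is hyperbolic. A totally
irreducible $M$ is diagonalisable, and neither an eigenvalue nor a
quotient of two distinct eigenvalues is a root of unity. By
Kronecker's theorem, the common spectral radius $\lambda$ of $M$ and
$M^{-1}$ then exceeds $1$, and we put $\tau=\tau_n=\log n/\log\lambda$.

\subsection{Quasimodes and their limits}

Two notions of an approximate eigenvector will be used.

\begin{defin}\label{def:modes}
  A unit vector $\psi\in\cH_n$ is a \emph{quasimode of width} $w$ when
  $\lVert U\psi-\ee^{\ii\theta}\psi\rVert\le w$ for some
  $\theta\in\RR$. For $c>0$, it is a \emph{$c$-mode} when, for some
  $\theta\in\RR$, it is a linear combination of eigenvectors of $U$
  with eigenvalues in the arc
  $\{\ee^{\ii\alpha} : \lvert\alpha-\theta\rvert\le c/\tau_n\}$.
\end{defin}

A $c$-mode has width $c/\tau_n$. Conversely, for any fixed $c>0$, a
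quasimode of width $o(1/\log n)$ is within distance $o(1)$ of a
$c$-mode. If $\psi$ has width $w$ and $F$ is any operator, one has
\begin{equation}\label{eq:drift}
   \bigl\lvert\langle U^{-j}FU^{j}\psi,\psi\rangle
   -\langle F\psi,\psi\rangle\bigr\rvert
   \, \le \, 2\lvert j\rvert\, w\,\lVert F\rVert .
\end{equation}

A \emph{semiclassical measure} of a sequence of unit vectors
$\psi_n\in\cH_n$ is a measure $\nu$ such that, along a subsequence,
$\langle\Op(f)\psi_n,\psi_n\rangle\to\int f\dd\nu$ for all smooth $f$.
By Fact~\ref{fact:calculus}, every subsequence has such a measure, and
it is a probability measure. It is invariant under $M$ when the widths
tend to $0$, by \eqref{eq:egorov} and \eqref{eq:drift}. The sequence
\emph{equidistributes} when Lebesgue measure $\Leb$ is its only
semiclassical measure, which means
$\langle W(u)\psi_n,\psi_n\rangle\to 0$ for all $u\ne 0$.

\subsection{Band-limited functions}

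For $h\in L^2(\RR)$, let
$\widehat h(y)=\int h(t)\,\ee^{-\ii yt}\dd t$, and define
\begin{equation}\label{eq:slepian}
   \varLambda(c) \, := \, \sup\Bigl\{\int_{-1/2}^{1/2}
   \lvert h\rvert^2\dd t \; : \; \lVert h\rVert_2=1,\;
   \operatorname{supp}\widehat h\subset[-c,c]\Bigr\}.
\end{equation}
This is the squared norm of the product of the two projections that
limit time to $[-\frac12,\frac12]$ and frequency to $[-c,c]$.
Equivalently, it is the top eigenvalue of the kernel
$\frac{\sin c(s-t)}{\pi(s-t)}$ on $L^2[-\frac12,\frac12]$, whose
eigenfunctions are the prolate spheroidal functions \cite{SP}. One has
$0<\varLambda(c)<1$, with $\varLambda(c)\sim c/\pi$ for $c\to0$ and
$\varLambda(c)\to1$ for $c\to\infty$.

\begin{fact}\label{fact:boas}
  Let $\sigma$ be a finite positive measure on $\RR$ with
  $\int\ee^{\ii ty}\dd\sigma(y)=0$ for all $\lvert t\rvert>1$. Then,
  $\sigma([-c,c])\le\varLambda(c)\,\sigma(\RR)$.
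\end{fact}
\begin{proof}
  By the Fej\'er--Riesz theorem on the line, see \cite{BK}, the
  measure $\sigma$ has density $\lvert\widehat h\rvert^2/2\pi$ for
  some $h\in L^2(\RR)$ with support in $[-\frac12,\frac12]$. The
  product of two projections has the same norm in either order, which
  gives the claim.
\end{proof}

\subsection{Operators that commute up to phases}

The next lemma bounds a product of two averages of unitary operators
in terms of their commutators alone. The device of swapping two
operators and recognising a Gram matrix is familiar from the bounds
for sums of Pauli operators via the Lov\'asz number, compare
\cite{HO}.

\begin{lemma}\label{lem:swap}
  Let $a,b$ be independent random variables with finitely many values,
  and let $V^{}_a$, $V'_b$ be unitary operators with
  $V^{}_aV'_b=e(z(a,b))\,V'_bV^{}_a$. Set $A=\EE\,\alpha_aV_a$ and
  $B=\EE\,\beta_bV'_b$, where $\alpha_a$, $\beta_b$ are complex
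  numbers of modulus at most $1$.
\begin{itemize}
\item[{\rm (a)}] With independent copies $a'$ of $a$ and $b'$ of $b$,
  one has
\[
   \lVert AB\rVert^4 \, \le \,
   \EE\, e\bigl(z(a,b)-z(a',b)-z(a,b')+z(a',b')\bigr).
\]
\item[{\rm (b)}] If $a$ and $b$ have the same distribution and
  $z(a,b)=\varDelta Z(a)Z(b)/n$, with $\varDelta\in\ZZ$ and an
  integer-valued function $Z$, one has
  $\lVert AB\rVert\le\sqrt{n}\;
  \PP\bigl(n\mid\varDelta\,(Z(a)-Z(b))\bigr)$.
\end{itemize}
\end{lemma}
\begin{proof}
  For unit vectors $\psi$ and $\varphi$, put $x_a=\alpha_aV_a\psi$ and
  $y_b=\overline{\beta_b}\,(V'_b)^*\varphi$. These vectors have norm
  at most $1$, and the commutation rule gives
\begin{equation}\label{eq:gram}
   \langle AB\psi,\varphi\rangle \, = \,
   \EE\, e(z(a,b))\,\langle x_a,y_b\rangle .
\end{equation}
  By the Cauchy--Schwarz inequality, the squared modulus of this is at
  most
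\[
   \EE_b\,\bigl\lVert\EE_a\, e(z(a,b))\,x_a\bigr\rVert^2 \, \le \,
   \EE_{a,a'}\bigl\lvert\EE_b\, e\bigl(z(a,b)-z(a',b)\bigr)\bigr\rvert ,
\]
  and a second application proves (a).

  For (b), let $n'=n/\gcd(n,\varDelta)$. For a residue $r$ mod $n'$,
  let $\xi_r$ and $\eta_r$ be the contributions to $\EE\,x_a$ and
  $\EE\,y_b$ from the events $Z(a)\equiv r$ and $Z(b)\equiv r$. Both
  have norm at most $\PP(Z\equiv r)$. Now, \eqref{eq:gram} equals
  $\sum_{r,s}e(\varDelta rs/n)\langle\xi_r,\eta_s\rangle$, and the
  $n'\!\times n'$ matrix with entries $e(\varDelta rs/n)$ is
  $\sqrt{n'}$ times a unitary one. This yields the bound
  $\sqrt{n'}\sum_r\PP(Z\equiv r)^2$, where the sum is the probability
  in the claim.
\end{proof}

\section{Orbit statistics beyond the Ehrenfest time}\label{sec:orbits}

By \eqref{eq:weyl} and \eqref{eq:egorov}, the commutator of two Weyl
operators at time lag $j$ is a character of $\TT^d$, evaluated at a
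point $M^jy/n$ of $L_n$ with fixed $y\in\ZZ^d$. Up to time $\tau_n$,
this point stays near $0$, and the evolution is classical. We need to
know what it does afterwards. From now on, $\EE_{s\le j\le t}$ denotes
the mean over the integers $j$ in the indicated range.

\subsection{Normal sets of denominators}

\begin{defin}\label{def:normal}
  Let $M$ be totally irreducible. An infinite set $\cN\subset\NN$ is
  \emph{normal} for $M$ when, for each $0\ne y\in\ZZ^d$ and each
  integer $K\ge2$, the orbit segments
\[
   \bigl(M^jy/n\bigr)_{\tau_n\le j\le K\tau_n}
\]
  in $L_n$ become uniformly distributed in $\TT^d$ as $n\to\infty$ in
  $\cN$.
\end{defin}

By Weyl's criterion, this means that
$\EE_{\tau_n\le j\le K\tau_n}\,e(uM^jy/n)\to0$ for all non-zero $u$
and $y$. Two classical estimates show that normality is the rule. The
first is due to Evertse and to van der Poorten and Schlickewei, see
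\cite[Thm.~2.3]{EPSW}. It is obvious when there is a single dominant
root, as for $d=2$.

\begin{fact}\label{fact:growth}
  Let $(w_j)_{j\ge0}$ be a non-zero linear recurrence sequence of
  integers. Assume that no quotient of distinct characteristic roots
  is a root of unity, and that their largest modulus $\varrho$ exceeds
  $1$. Then, $\lvert w_j\rvert=\varrho^{\,j+o(j)}$ as $j\to\infty$.
  \qed
\end{fact}

\begin{fact}\label{fact:vdc}
  For $\eps>0$ and $C>1$, one has $\sum_{X<n\le2X}e(w/n)=o(X)$ as
  $X\to\infty$, uniformly for $X^{1+\eps}\le\lvert w\rvert\le X^C$.
\end{fact}
\begin{proof}
  For $\lvert w\rvert\le X^{3/2}$, this is the Kusmin--Landau
  inequality. Otherwise, apply van der Corput's test for the $k$-th
  derivative, with $k\ge2$ chosen so that $\lvert w\rvert X^{-k-1}$
  lies between $X^{-3/2}$ and $X^{-1/2}$; see \cite[Ch.~2]{GK} for
  both.
\end{proof}

\begin{lemma}\label{lem:density}
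  Let $\varrho_0>1$ and $t_n=\log n/\log\varrho_0$. Consider countably
  many integer sequences $(w_j)$, each with
  $\lvert w_j\rvert=\varrho^{\,j+o(j)}$ for some
  $\varrho\ge\varrho_0$. Then, there is a set $\cN$ of density one
  such that $\EE_{t_n\le j\le Kt_n}\,e(w_j/n)\to0$ along $\cN$, for
  each of these sequences and each integer $K\ge2$.
\end{lemma}
\begin{proof}
  Fix a sequence and $K$, and let $t=\log X/\log\varrho_0$. For
  $X<n\le2X$, replacing $t_n$ by $t$ changes the mean by $o(1)$.
  Consider
\[
   \frac1X\sum_{X<n\le2X}\bigl\lvert\EE_{t\le j\le Kt}\,
   e(w_j/n)\bigr\rvert^2 \, = \, \EE_{t\le j,j'\le Kt}\;
   \frac1X\sum_{X<n\le2X}e\Bigl(\frac{w_j-w_{j'}}{n}\Bigr).
\]
  Given $\eps>0$, all but a proportion $O(\eps)+o(1)$ of the pairs
  satisfy $\lvert j-j'\rvert\ge\eps t$. For such a pair, say with
  $j>j'$, one has $j\ge(1+\eps)t$ and
  $\lvert w_j-w_{j'}\rvert=\varrho^{\,j+o(t)}$. For large $X$, this
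  lies between $X^{1+\eps/2}$ and a fixed power of $X$, so
  Fact~\ref{fact:vdc} applies. Hence, the displayed quantity tends to
  $0$, and our mean tends to $0$ along a set of density one. The usual
  diagonal argument provides one such set for countably many
  conditions.
\end{proof}

\begin{prop}\label{prop:normal}
  Every totally irreducible $M$ has a normal set of density one.
\end{prop}
\begin{proof}
  Let $u,y\ne0$. By irreducibility, the vectors $uM^j$ span $\QQ^d$,
  so $w_j=uM^jy$ is a non-zero sequence, and all eigenvalues of $M$
  are among its characteristic roots. Fact~\ref{fact:growth} applies
  with $\varrho=\lambda$, and so does Lemma~\ref{lem:density} with
  $\varrho_0=\lambda$.
\end{proof}

\subsection{Decoupling of averaged observables}

For $u\ne0$ and $J\in\NN$, consider the ergodic average of a character
and its quantisation,
\begin{equation}\label{eq:block}
   f_{u,J}(x)=\frac1J\sum_{k=0}^{J-1}e(uM^kx),\qquad
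   F_{u,J}=\Op(f_{u,J})=\frac1J\sum_{k=0}^{J-1}W(uM^k).
\end{equation}
When $J$ is large, $F_{u,J}$ is only sensitive to states that are far
from being equidistributed. The following result says that such a
state does not return to this condition after the Ehrenfest time.

\begin{prop}\label{prop:decouple}
  Fix $u,u'\in\ZZ^d$ and integers $J\ge1$, $K\ge2$. Let $n\to\infty$
  along a set on which $t_n\to\infty$ and
\begin{equation}\label{eq:hyp}
   \EE_{t_n\le j\le Kt_n}\,e\bigl(\omega(vM^j,v')/n\bigr)
   \, \longrightarrow \, 0
\end{equation}
  for all $v=u(M^k-M^{k'})$ and $v'=u'(M^\ell-M^{\ell'})$ with
  $k\ne k'$ and $\ell\ne\ell'$. Then,
\begin{equation}\label{eq:decouple}
   \limsup_{n}\;\EE_{t_n\le j\le Kt_n}\,
   \lVert F_{u,J}\,U^jF_{u',J}\rVert \, \le \, (2/J)^{1/4}.
\end{equation}
  If $M$ is totally irreducible, this holds along any normal set, for
  $t_n=\tau_n$ and all $u,u'\ne0$.
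\end{prop}
\begin{proof}
  The norm in question is that of the product of
  $U^{-j}F_{u,J}U^j=\EE_k\,W(uM^{k+j})$ with $\EE_\ell\,W(u'M^\ell)$,
  where $0\le k,\ell<J$. Lemma~\ref{lem:swap}(a) gives
\[
   \lVert F_{u,J}\,U^jF_{u',J}\rVert^4 \, \le \,
   \EE_{k,k',\ell,\ell'}\;
   e\Bigl(\tfrac1n\,\omega\bigl(u(M^k-M^{k'})M^j,\,
   u'(M^\ell-M^{\ell'})\bigr)\Bigr).
\]
  Take the mean over $j$. The terms with $k=k'$ or $\ell=\ell'$
  contribute at most $2/J$, and the finitely many others tend to $0$
  by \eqref{eq:hyp}. H\"older's inequality yields \eqref{eq:decouple}.

  In the totally irreducible case, $v$ and $v'$ are non-zero because
  no eigenvalue is a root of unity. Also, $\omega(vM^j,v')=vM^jy$ for
  a non-zero $y\in\ZZ^d$ that depends only on $v'$. So, \eqref{eq:hyp}
  follows from normality.
\end{proof}

\section{Semiclassical measures of logarithmic quasimodes}
\label{sec:measures}

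We assume $M$ to be totally irreducible until
Section~\ref{sec:general}.

\subsection{The weight of the singular part}

Let $\nu$ be an invariant probability measure, and let $G$ be the
invariant set of all $x$ with $f_{u,J}(x)\to0$ as $J\to\infty$, for
every $u\ne0$. Since $\int_Ge(ux)\dd\nu=\int_Gf_{u,J}\dd\nu\to0$, the
restriction of $\nu$ to $G$ is a multiple of $\Leb$. With
$s(\nu):=1-\nu(G)$, we thus have
\begin{equation}\label{eq:split}
   \nu \, = \, \bigl(1-s(\nu)\bigr)\Leb \, + \, s(\nu)\,\mu
\end{equation}
for an invariant probability measure $\mu$. The second part can be
captured by an observable that inherits the decoupling property.

\begin{lemma}\label{lem:cutoff}
  Let $\cN$ be normal, $\nu$ an invariant probability measure, and
  $\eps>0$. Then, there is a smooth function $0\le\chi\le1$ with
  $\int\chi^2\dd\nu\ge s(\nu)-\eps$ such that, for all $K\ge2$,
\[
   \limsup_{n\in\cN}\;\EE_{\tau\le j\le K\tau}\,
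   \lVert\Op(\chi)\,U^j\Op(\chi)\rVert \, \le \, \eps .
\]
\end{lemma}
\begin{proof}
  By Birkhoff's theorem, all limits $\lim_Jf_{u,J}(x)$ exist for
  $\nu$-almost every $x$. Outside $G$, one of them is non-zero. We can
  therefore find a finite set $\cU\subset\ZZ^d\setminus\{0\}$ and
  $\gamma>0$ such that
  $\varPhi_J=\sum_{u\in\cU}\lvert f_{u,J}\rvert^2$ has a limit larger
  than $2\gamma$ on a set of measure at least $s(\nu)-\eps/2$. Choose
  a smooth $\vartheta\colon\RR\to[0,1]$ that vanishes on
  $(-\infty,\gamma]$ and equals $1$ on $[2\gamma,\infty)$, and set
  $\chi=\vartheta(\varPhi_J)$. By Fatou's lemma,
  $\int\chi^2\dd\nu\ge s(\nu)-\eps$ for all large $J$.

  Now, $\chi=\sum_{u\in\cU}a_uf_{u,J}$ with the smooth functions
  $a_u=\overline{f_{u,J}}\;\vartheta(\varPhi_J)/\varPhi_J$, which
  satisfy $\lvert a_u\rvert\le\gamma^{-1/2}$. By
  Fact~\ref{fact:calculus}, $\Op(\chi)$ agrees with both
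  $\sum_u\Op(a_u)F_{u,J}$ and $\sum_uF_{u,J}\Op(a_u)$, up to $o(1)$ in
  norm. Uniformly in $j$, this gives
\[
   \lVert\Op(\chi)\,U^j\Op(\chi)\rVert \, \le \, \frac1\gamma
   \sum_{u,u'\in\cU}\lVert F_{u,J}\,U^jF_{u',J}\rVert \, + \, o(1).
\]
  By Proposition~\ref{prop:decouple}, the upper limit in the claim is
  at most $\gamma^{-1}\card(\cU)^2\,(2/J)^{1/4}$. As $\cU$ and
  $\gamma$ do not depend on $J$, it remains to take $J$ large.
\end{proof}

The singular part of a state thus lives for at most one Ehrenfest
time, and the uncertainty principle between time and frequency limits
its share in a $c$-mode.

\begin{prop}\label{prop:upper}
  If $\nu$ is a semiclassical measure of a sequence of $c$-modes along
  a normal set, then $s(\nu)\le\varLambda(c)$.
\end{prop}
\begin{proof}
  Pass to a subsequence along which the $c$-modes $\psi_n$ converge to
  $\nu$. For fixed real $\chi$, Fact~\ref{fact:calculus} gives
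  $\lVert\Op(\chi)\psi_n\rVert^2\to\int\chi^2\dd\nu$. Apply
  Lemma~\ref{lem:cutoff} with $\eps$ tending to $0$ sufficiently
  slowly as $n\to\infty$. We obtain Hermitian operators $B_n$ with
  $\lVert B_n\rVert\le1+o(1)$ and
  $\lVert B_n\psi_n\rVert^2\ge s(\nu)-o(1)$ such that, for each fixed
  $K$,
\begin{equation}\label{eq:nomemory}
   \frac1\tau\sum_{\tau\le\lvert j\rvert\le K\tau}
   \lVert B_nU^jB_n\rVert \, \longrightarrow \, 0 .
\end{equation}
  Here, negative $j$ are covered by taking adjoints.

  Let $P_n$ be the spectral projection of $U$ for the arc, with centre
  $\theta_n$, that belongs to $\psi_n$. Then,
  $\lVert B_n\psi_n\rVert\le\lVert B_nP_n\rVert=\lVert P_nB_n\rVert
  =\lVert P_n\xi_n\rVert$, where $\xi_n=B_n\varphi_n$ for a suitable
  unit vector $\varphi_n$. Let $\sigma_n$ be the spectral measure of
  $\xi_n$, transported to $[-\pi\tau,\pi\tau)$ by writing the
  eigenvalues as $\exp(\ii\theta_n+\ii y/\tau)$. It has mass at most
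  $1+o(1)$ and satisfies
\begin{equation}\label{eq:sigma}
   \sigma_n([-c,c])\ge s(\nu)-o(1), \qquad
   \Bigl\lvert\int\ee^{\ii jy/\tau}\dd\sigma_n(y)\Bigr\rvert
   =\lvert\langle U^j\xi_n,\xi_n\rangle\rvert
   \le\lVert B_nU^jB_n\rVert .
\end{equation}
  Let $\sigma$ be a vague limit point of the $\sigma_n$. Its mass is
  at most $1$, and $\sigma([-c,c])\ge s(\nu)$ because $[-c,c]$ is
  compact.

  Take a smooth function $\beta$ with compact support in
  $\{\lvert t\rvert>1\}$. By Poisson summation,
\[
   \frac1\tau\sum_{j\in\ZZ}\beta(j/\tau)\,\ee^{-\ii jy/\tau}
   \, = \sum_{\ell\in\ZZ}\widehat\beta(y+2\pi\tau\ell)
   \, = \, \widehat\beta(y)+o(1),
\]
  uniformly for $\lvert y\rvert\le\pi\tau$. Integrate this against
  $\sigma_n$. The left-hand side tends to $0$ by \eqref{eq:nomemory}
  and \eqref{eq:sigma}. Since $\widehat\beta$ vanishes at infinity, we
  get $\int\widehat\beta\dd\sigma=0$. As $\beta$ was arbitrary, the
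  Fourier transform of $\sigma$ vanishes outside $[-1,1]$, and
  Fact~\ref{fact:boas} shows that
  $s(\nu)\le\sigma([-c,c])\le\varLambda(c)$.
\end{proof}

\subsection{Scars of maximal weight}

The bound is attained by time averages of a wave packet, a
construction that goes back to \cite{FND,Br,EN}. Averaging over the
centre of the arc removes the need to estimate any overlaps, so that
no condition on $n$ is required.

\begin{prop}\label{prop:lower}
  Let $\varOmega$ be a periodic orbit of $M$, and $c>0$. Then, there
  are $c$-modes $\psi_n$, for all $n\ge2$, such that each of their
  semiclassical measures satisfies $\nu(\varOmega)\ge\varLambda(c)$.
\end{prop}
\begin{proof}
  Take $x=(x_1,x_2)\in\varOmega$ and a smooth bump function $b$ on
  $\RR^g$. For large $n$, let $\varphi\in\cH_n$ be the unit vector
  proportional to $e(q\cdot x_1)\,b\bigl((q-nx_2)/\sqrt n\,\bigr)$,
  where $q$ runs through the representatives closest to $nx_2$. For
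  the standard basis vectors $u$, one has
  $\lVert W(u)\varphi-e(ux)\varphi\rVert=O(n^{-1/2})$ by inspection.
  With \eqref{eq:weyl}, the same norm is
  $O(\lvert u\rvert n^{-1/2}+\lvert u\rvert^2/n)$ for general $u$.
  Since $\lvert uM^j\rvert=O(\lvert u\rvert\lambda^{\lvert j\rvert})$,
  it follows that, for smooth $f$ and fixed $t_0<\frac12$,
\begin{equation}\label{eq:packet}
   \langle\Op(f)\,U^j\varphi,U^j\varphi\rangle \, = \, f(M^jx)+o(1),
   \quad\text{uniformly for }\lvert j\rvert\le t_0\tau .
\end{equation}

  Now, fix $\eps>0$ and a smooth $f\ge0$ that equals $1$ on
  $\varOmega$. By \eqref{eq:slepian}, there are $t_0<\frac12$ and a
  Schwartz function $h$ with $\lVert h\rVert_2=1$,
  $\operatorname{supp}\widehat h\subset[-c,c]$ and
  $\int_{-t_0}^{t_0}\lvert h\rvert^2\dd t\ge\varLambda(c)-\eps$. Put
\[
   \psi_\theta \, = \, \tau^{-1/2}\sum_{j\in\ZZ}h(j/\tau)\,
   \ee^{-\ii j\theta}\,U^j\varphi .
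\]
  By Poisson summation, $\sum_jh(j/\tau)\,\ee^{\ii j(\alpha-\theta)}$
  vanishes unless $\alpha$ is within $c/\tau$ of $\theta$ mod $2\pi$.
  So, $\psi_\theta$ is a multiple of a $c$-mode. For any operator $F$,
  Parseval's identity gives
\[
   \frac1{2\pi}\int_0^{2\pi}\langle F\psi_\theta,\psi_\theta\rangle
   \dd\theta \, = \, \frac1\tau\sum_{j\in\ZZ}
   \lvert h(j/\tau)\rvert^2\,\langle FU^j\varphi,U^j\varphi\rangle .
\]
  For $F=\one$, this tends to $1$. For $F=\Op(f)$, it is at least
  $\varLambda(c)-\eps-o(1)$, where we use \eqref{eq:packet} for
  $\lvert j\rvert\le t_0\tau$ and $\Op(f)\ge-o(1)$ for all other $j$.
  For each large $n$, some $\theta$ thus satisfies
  $\langle\Op(f)\psi_\theta,\psi_\theta\rangle
  >(\varLambda(c)-2\eps)\lVert\psi_\theta\rVert^2$. In particular,
  $\psi_\theta\ne0$, and we may normalise it.

  Finally, let $f_1\ge f_2\ge\dots$ be such functions that decrease to
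  the indicator function of $\varOmega$, and use $f=f_i$ and
  $\eps=1/i$ with $i=i(n)\to\infty$. If $i(n)$ grows slowly enough,
  Fact~\ref{fact:calculus} gives $\Op(f_k)\ge\Op(f_{i(n)})-o(1)$ for
  each fixed $k$. Every semiclassical measure then satisfies
  $\int f_k\dd\nu\ge\varLambda(c)$ for all $k$, which is the claim.
\end{proof}

\subsection{Complete determination of the semiclassical measures}

One further ingredient is needed. For a toral automorphism with no
root of unity among its eigenvalues, the invariant probability
measures carried by single periodic orbits are weakly dense in the set
of all invariant probability measures. This was shown in \cite{Si} for
the hyperbolic case and in \cite{Ma} in general. We can now state our
main result.

\begin{theorem}\label{thm:main}
  Let $M$ be totally irreducible, and let $\cN$ be any normal set, for
  instance the set of density one from
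  Proposition~$\ref{prop:normal}$. For $c>0$ and a probability measure
  $\nu$ on $\TT^d$, the following statements are equivalent:
\begin{itemize}
\item[{\rm (a)}] $\nu$ is a semiclassical measure of a sequence of
  $c$-modes $(\psi_n)_{n\in\cN}$;
\item[{\rm (b)}] $\nu$ is the only semiclassical measure of some such
  sequence;
\item[{\rm (c)}] $\nu=\bigl(1-\varLambda(c)\bigr)\Leb
  +\varLambda(c)\,\mu$ for an $M$-invariant probability measure $\mu$.
\end{itemize}
\end{theorem}
\begin{proof}
  Clearly, (b) implies (a). If (a) holds, $\nu$ is invariant and
  $s(\nu)\le\varLambda(c)$ by Proposition~\ref{prop:upper}. Moving the
  surplus of Lebesgue measure in \eqref{eq:split} to the second term
  gives (c).

  Next, let $\mu$ be the invariant probability measure on a periodic
  orbit $\varOmega$, and take the $c$-modes from
  Proposition~\ref{prop:lower}. Each of their semiclassical measures
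  along $\cN$ has the form (c), with some $\mu'$ in place of $\mu$,
  and gives mass at least $\varLambda(c)$ to $\varOmega$. This forces
  $\mu'(\varOmega)=1$, hence $\mu'=\mu$. So, (c) implies (b) for such
  $\mu$. By a diagonal argument, the measures with property (b) form a
  weakly closed set, and the density of the periodic orbit measures
  completes the proof.
\end{proof}

\begin{coro}\label{coro:que}
  Let $M$ be totally irreducible. Along any normal set, all quasimodes
  of width $o(1/\log n)$ equidistribute. For every $\eps>0$, on the
  other hand, there are quasimodes of width $\eps/\log n$ that do not
  equidistribute along any infinite set.
\end{coro}
\begin{proof}
  In the first case, the quasimodes are within $o(1)$ of $c$-modes for
  every $c>0$. Their semiclassical measures thus satisfy
  $s(\nu)\le\inf_c\varLambda(c)=0$. The second claim is
  Proposition~\ref{prop:lower} with $c=\eps/\log\lambda$.
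\end{proof}

\begin{example}
  One has $\varLambda(1)\approx0.310$, $\varLambda(2)\approx0.573$ and
  $\varLambda(4)\approx0.881$; see \cite{SP}, where the parameter is
  $c/2$. For almost all $n$, a state with spectrum in an arc of length
  $2/\tau_n$ is therefore about $69\%$ Lebesgue in the limit, while
  the remaining part is arbitrary. In contrast, the exact eigenvectors
  of \cite{FND} have the limit $\frac12\Leb+\frac12\delta_0$. They
  live on lattices where the orbits return to the vicinity of $0$
  after about $2\tau_n$ steps. For $d=2$, some condition on $n$ is
  thus unavoidable. \exend
\end{example}

\begin{remark}
  Corollary~\ref{coro:que} also measures the stability of QUE. Along a
  normal set, the eigenvectors of \emph{any} unitary operators
  $\widetilde U_n$ with $\lVert\widetilde U_n-U_n\rVert=o(1/\log n)$
  equidistribute. On the other hand, moving all eigenvalues in an arc
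  to its centre, in the spirit of \cite{CKS}, turns a given $c$-mode
  into an eigenvector at a cost of $c/\tau_n$ in norm. \exend
\end{remark}

\subsection{General symplectic matrices}\label{sec:general}

Let us now drop the irreducibility. A subspace of $\QQ^d$ is
\emph{isotropic} when $\omega$ vanishes on it. The second part of the
following result is essentially Kelmer's construction \cite{Ke}, which
we include in the form needed for powers of $M$.

\begin{theorem}\label{thm:dichotomy}
  For $M\in\Sp(d,\ZZ)$ with $M\equiv\one$ mod $2$, one has the
  following dichotomy.
\begin{itemize}
\item[{\rm (a)}] If no positive power of $M$ leaves a non-zero
  isotropic subspace of $\QQ^d$ invariant, there is a set of density
  one along which all quasimodes of width $o(1/\log n)$
  equidistribute.
\item[{\rm (b)}] Otherwise, there are eigenvectors $\psi_n$ of $U_n$
  that do not equidistribute along any infinite set.
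\end{itemize}
\end{theorem}
\begin{proof}
  In case (a), no eigenvalue is a root of unity, as a power of $M$
  would otherwise fix a rational line. Replacing $M$ and $U$ by a
  fixed power, which preserves the hypothesis and the order of the
  width, we may assume that no quotient of distinct eigenvalues is a
  root of unity. By Kronecker's theorem, there is $\varrho_0>1$ such
  that each irreducible factor of the characteristic polynomial has a
  root of modulus at least $\varrho_0$. Put
  $t_n=\log n/\log\varrho_0$.

  Let $u\ne0$. The rational span $V$ of the vectors $uM^j$ is
  invariant, hence not isotropic. For $k\ne k'$, the matrix
  $M^k-M^{k'}$ is invertible, so the orbit of $v=u(M^k-M^{k'})$ also
  spans $V$. For two such vectors $v$ and $v'$, the sequence
  $w_j=\omega(vM^j,v')$ is therefore non-zero, and
  Fact~\ref{fact:growth} applies to it with some
  $\varrho\ge\varrho_0$. Lemma~\ref{lem:density} gives a set of
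  density one on which \eqref{eq:hyp} holds for all pairs $(-u,u)$ and
  all $K$.

  Write $F=F_{u,J}$, so that $F^*=F_{-u,J}$, and let
  $S=\EE_{0\le j\le Kt_n}\,U^{-j}FU^j$. Then,
\[
   \lVert S\rVert^2 \, \le \, \EE_{0\le i,j\le Kt_n}
   \lVert F^*U^{\lvert i-j\rvert}F\rVert
   \, \le \, \frac2K+2\,(2/J)^{1/4}+o(1),
\]
  by the trivial bound for $\lvert i-j\rvert<t_n$ and by
  \eqref{eq:decouple} otherwise. If $\psi_n$ has width $o(1/\log n)$,
  Eq.~\eqref{eq:drift} shows that
  $\langle W(u)\psi_n,\psi_n\rangle=\langle S\psi_n,\psi_n\rangle+o(1)$.
  As $J$ and $K$ are arbitrary, (a) follows.

  For (b), let $V\ne\{0\}$ be isotropic and invariant under $M^r$, and
  put $\varGamma=V\cap\ZZ^d$. Then, $u\mapsto W(u)$ is a
  representation of $\varGamma$ with $W(nu)=(-1)^{nu_1\cdot u_2}\one$.
  Let $\chi$ be a character that occurs in it. Conjugation by $W(v)$
  multiplies $\chi$ by $e(\pm\omega(\cdot,v)/n)$. As $\varGamma$ is
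  primitive, these factors comprise all characters of order dividing
  $n$. Hence, the trivial character occurs when $n$ is even, and
  $\chi^n$ occurs when $n$ is odd. In both cases, the space of vectors
  fixed by all $W(2u)$ with $u\in\varGamma$ is non-zero. It is
  invariant under $U^r$, and thus contains a unit eigenvector
  $\varphi$ of $U^r$. Since $\varphi$ is a sum of at most $r$
  orthogonal eigenvectors of $U$, some unit eigenvector $\psi_n$ of
  $U$ has $\lvert\langle\psi_n,\varphi\rangle\rvert^2\ge1/r$. Fix
  $0\ne u\in\varGamma$, and let $a(x)=\EE_{0\le j<2r}\,e(2jux)$. Then,
  $\Op(a)^*\varphi=\varphi$ and
\[
   \langle\Op(\lvert a\rvert^2)\psi_n,\psi_n\rangle
   \, = \, \lVert\Op(a)\psi_n\rVert^2
   \, \ge \, \lvert\langle\psi_n,\varphi\rangle\rvert^2
   \, \ge \, \frac1r ,
\]
  whereas $\int\lvert a\rvert^2\dd x=1/2r$.
\end{proof}

\begin{example}
  Consider two uncoupled copies $M=B\oplus B$ of a hyperbolic
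  $2\!\times\!2$-matrix, a case outside the scope of \cite{KORS}. The
  orbit of $(u,u')$ under any power of $M$ spans an isotropic subspace
  if and only if $Q(u)+Q(u')=0$. Here, $Q(u)=\omega(u,uB)$ is
  essentially the binary form that decides local conjugacy in
  \cite{BRW}. For
  $B=\left(\begin{smallmatrix}7&12\\4&7\end{smallmatrix}\right)$, one
  has $Q=4(3u_1^2-u_2^2)$. As $3$ is not a sum of two rational
  squares, there is no non-trivial solution, and QUE holds for almost
  all $n$. For
  $B=\left(\begin{smallmatrix}1&2\\2&5\end{smallmatrix}\right)$, the
  form $Q$ represents both $2$ and $-2$, and QUE fails along every
  sequence. \exend
\end{example}

\section{The exceptional lattices of the $2$-torus}
\label{sec:exceptional}

Let $d=2$ and let $M$ be hyperbolic. In this case, far fewer lattices
have to be excluded if one only asks for equidistribution. The reason
is an identity that expresses the symmetry between $M$ and $M^{-1}$.

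\subsection{Sparse sums of a recurrence sequence}

Define integers $p_s$, for $s\in\ZZ$, by $p_0=0$, $p_1=1$ and
$p_{s+1}=\trace(M)\,p_s-p_{s-1}$. Then, $M^s=p_sM-p_{s-1}\one$, see
\cite[Lemma~1]{BRW}. The same formula holds for $M^{-1}$, which has
the same trace and determinant, so that
\begin{equation}\label{eq:line}
   M^s-M^{-s} \, = \, p_s\,(M-M^{-1}).
\end{equation}
Thus, the chords of an orbit that are symmetric about a given time are
all parallel, and the corresponding Weyl operators commute.

\begin{fact}\label{fact:sparse}
  Let $s$ be uniformly distributed on the integers with
  $\lvert s\rvert<R$, and let $Z$ and $Z'$ be independent sums of $m$
  independent copies of $p_s$. Then, $\PP(Z=Z')\le(Cm/R)^m$ with an
  absolute constant $C$.
\end{fact}
\begin{proof}
  The probability equals $\int_0^1\lvert\EE_s\,e(p_sx)\rvert^{2m}\dd x$.
  One has $p_{-s}=-p_s$ and $\lvert p_{s+1}\rvert\ge2\lvert p_s\rvert$
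  for $s\ge1$. For trigonometric polynomials with such lacunary
  frequencies, the $L^{2m}$-norm is $O(\sqrt m\,)$ times the
  $L^2$-norm \cite[Ch.~V.8]{Zy}, and the latter is $(2R-1)^{-1/2}$
  here.
\end{proof}

The next proof relates matrix elements to congruences via moments, as
in \cite{KR,Bo}, but with moments of order proportional to $\log n$.
It then averages over the modulus by means of the divisor bound, a
device that is also used in \cite{EV,CVY}.

\begin{prop}\label{prop:count}
  Let $0\ne u\in\ZZ^2$ and $0<\delta,\eps<1$. There is a constant $K$
  such that, with $R=\lceil K\log X\rceil$, the operator
  $S=\frac1R\sum_{k=0}^{R-1}W(uM^{2k})$ on $\cH_n$ satisfies
  $\lVert S\rVert\le\delta$ for all but $O(X^{1/2+\eps})$ integers $n$
  with $X<n\le2X$.
\end{prop}
\begin{proof}
  Write $S^*S=\frac1R\sum_{a=0}^{2R-2}G_a$, where
\[
   G_a \, = \, \frac1R\sum_{\substack{0\le k,\ell<R\\ k+\ell=a}}
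   W(-uM^{2k})\,W(uM^{2\ell})
\]
  is Hermitian and of norm at most $1$. By \eqref{eq:line}, we have
  $u(M^{2\ell}-M^{2k})=p_{\ell-k}\,v_a$ with $v_a=u(M-M^{-1})M^a$.
  With $s$ as in Fact~\ref{fact:sparse}, this gives
\begin{equation}\label{eq:ga}
   G_a \, = \, 2\,\EE_s\,\gamma_{a,s}\,W(p_sv_a)
   \quad\text{with}\quad\lvert\gamma_{a,s}\rvert\le1 .
\end{equation}

  Suppose that $\lVert S\psi\rVert>\delta$ for a unit vector $\psi$,
  and let $\varPi_a$ be the spectral projection of $G_a$ for the
  interval $[\delta^2/4,1]$. Since $G_a\le\delta^2/4+\varPi_a$, one
  finds $\sum_a\lVert\varPi_a\psi\rVert^2>\delta^2R/2$. Put
  $H=\lceil12/\delta^2\rceil$. For large $X$, the range of $a$ splits
  into at most $3R/H$ blocks of at most $H$ consecutive integers, and
  one block $I$ has $\lVert\sum_{a\in I}\varPi_a\rVert\ge2$. This norm
  equals that of the block matrix $(\varPi_a\varPi_b)_{a,b\in I}$,
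  which is at most $1+H\max_{a\ne b}\lVert\varPi_a\varPi_b\rVert$. So,
  there are $a<b<a+H$ with $\lVert\varPi_a\varPi_b\rVert\ge1/H$. On
  the range of $\varPi_a$, the inverse of $G_a$ has norm at most
  $4/\delta^2$, and likewise for $b$. For every $m\in\NN$, we get
\begin{equation}\label{eq:large}
   \lVert G_a^mG_b^m\rVert \, \ge \, (\delta^2/4)^{2m}/H .
\end{equation}

  By \eqref{eq:ga}, $2^{-m}G_a^m$ is an average of the operators
  $W(Zv_a)$, with $Z$ as in Fact~\ref{fact:sparse} and with
  coefficients of modulus at most $1$. The same holds for $b$. The
  commutator of $W(Zv_a)$ and $W(Z'v_b)$ is $e(\varDelta ZZ'/n)$,
  where
\[
   \varDelta \, = \, \omega(v_a,v_b) \, = \, \omega(v_0,v_0M^{b-a}).
\]
  This integer is non-zero, because $M^{b-a}$ has no rational
  eigenvector, and it belongs to a set of fewer than $H$ values that
  does not depend on $n$ or $X$. Lemma~\ref{lem:swap}(b) and
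  \eqref{eq:large} now imply that every exceptional $n$ satisfies, for
  one of these values,
\begin{equation}\label{eq:divides}
   \PP\bigl(n\mid\varDelta(Z-Z')\bigr)
   \, \ge \, \frac{(\delta^2/8)^{2m}}{H\sqrt{2X}} .
\end{equation}

  Define $\eta>0$ by $2\eta\log(8/\delta^2)=\eps/2$, and choose
  $m=\lceil\eta\log X\rceil$ and $K=2C\eta\,\ee^{1/\eta}$. The
  right-hand side of \eqref{eq:divides} is then at least a constant
  times $X^{-(1+\eps)/2}$, while Fact~\ref{fact:sparse} gives
  $\PP(Z=Z')\le1/X$ for large $X$. If $Z\ne Z'$, the integer
  $\varDelta(Z-Z')$ is non-zero and bounded by a fixed power of $X$,
  so it has $O(X^{\eps/2})$ divisors. Consequently, the sum of the
  left-hand side of \eqref{eq:divides} over all $X<n\le2X$ and all
  $\varDelta$ is $O(X^{\eps/2})$. This leaves room for only
  $O(X^{1/2+\eps})$ exceptional $n$.
\end{proof}

\subsection{The size of the exceptional set}

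It remains to pass from time averages to quasimodes.

\begin{theorem}\label{thm:exceptional}
  Let $d=2$, let $M$ be hyperbolic, and let $w_n=o(1/\log n)$ be
  given. Then, there is a set $\cE\subset\NN$ with
\[
   \card\{n\in\cE : n\le X\} \, \le \, X^{1/2+o(1)}
\]
  such that all quasimodes of width $w_n$, and in particular all
  eigenvectors of $U_n$, equidistribute as $n\to\infty$ outside $\cE$.
\end{theorem}
\begin{proof}
  Let $\cE_i$ be the set of $n$ for which some quasimode $\psi$ of
  width $w_n$ has $\lvert\langle W(u)\psi,\psi\rangle\rvert>1/i$ for
  some $0<\lvert u\rvert\le i$. With $S$ as in
  Proposition~\ref{prop:count} and $K$ fixed, Eq.~\eqref{eq:drift}
  gives $\langle W(u)\psi,\psi\rangle=\langle S\psi,\psi\rangle+o(1)$.
  Using that proposition with $\delta=1/2i$ and summing over dyadic
  ranges, we see that $\cE_i$ has $O(X^{1/2+\eps})$ elements up to
  $X$, for each $\eps>0$. Choose $X_1<X_2<\dots$ such that this number
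  is at most $X^{1/2+1/i}$ for all $X\ge X_i$. Since the sets $\cE_i$
  increase with $i$, the set
  $\cE=\bigcup_i\{n\in\cE_i : n\ge X_i\}$ has both properties.
\end{proof}

\begin{coro}
  Let $d=2$, let $M$ be hyperbolic, and let $\cN\subset\NN$ be any set
  with at least $X^{\alpha}$ elements up to $X$, for some
  $\alpha>\frac12$ and all large $X$. Then, QUE holds along a subset
  of $\cN$ of relative density one. \qed
\end{coro}

Note that no information on the prime factors or the periods of the
elements of $\cN$ is required for this.

\begin{remark}
  Two questions remain open. For $d=2$, the set $\cE$ must be infinite
  by \cite{FND}, but we do not expect the exponent $\frac12$ to be
  optimal. For $d>2$, our method does not decide whether the
  eigenvectors of a totally irreducible cat map equidistribute along
  \emph{all} integers. \exend
\end{remark}

\end{document}
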